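# Weak coloring numbers of planar graphs and of all minor-closed classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, the maximum $r$-th weak coloring number in every proper minor-closed class of graphs. It is always $\Theta(r^a)$ or $\Theta(r^a\log r)$ for an integer $a$, and three explicit sequences of obstructions decide which. For planar graphs the answer is $\Theta(r^3)$, which disproves a conjecture of Joret and Micek. For $K_t$-minor-free graphs it is $\Theta(r^{t-2})$. For $K_{s,t}$-minor-free graphs with $t\ge s\ge3$ it is $\Theta(r^s)$, which proves a conjecture of van den Heuvel and Wood.

## 1. Introduction

Given a linear order on the vertices of a graph $G$, a vertex $u$ *weakly $r$-reaches* $v$ if $v$ is the least vertex of some $u$–$v$ path of length at most $r$. The *weak coloring number* $\operatorname{wcol}_r(G)$ is the minimum, over all orders, of the largest number of vertices weakly $r$-reached from one vertex. These numbers were introduced by Kierstead and Yang [10], and they characterize classes of bounded expansion [15]. For a class $\mathcal C$, put $\operatorname{wcol}_r(\mathcal C)=\sup_{G\in\mathcal C}\operatorname{wcol}_r(G)$.

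### Previous results

Hodor, La, Micek and Rambaud [6] determined $\operatorname{wcol}_r(\mathcal C)$ within a factor $O(r\log r)$ for every proper minor-closed class. In [7] they reduced this factor to $O(r)$, and to a constant for classes of bounded treewidth. Gaps remained in the central cases, listed below (see the tables in [7, 9]).

| Class | Known lower bound | Known upper bound | This paper |
|---|---|---|---|
| planar, or bounded genus | $\Omega(r^2\log r)$ [9] | $O(r^3)$ [4] | $\Theta(r^3)$ |
| $K_t$-minor-free, $t\ge5$ | $\Omega(r^{t-2})$ [3] | $O(r^{t-1})$ [4] | $\Theta(r^{t-2})$ |
| $K_{s,t}$-minor-free, $t\ge s\ge3$ | $\Omega(r^{s-1}\log r)$ [6, 9] | $O(r^s\log r)$ [6]; $O(r^3)$ if $s=3$ [5] | $\Theta(r^s)$ |

All three cases are posed as problems in [9]. Joret and Micek [9] conjectured $O(r^2\log r)$ for planar graphs, and the planar case is also Question 1 of [6]. Van den Heuvel and Wood [5] conjectured $O(r^s)$ in the last case.

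### New results

**Theorem 1.** *For every $n\ge1$ there is a planar graph $G$ with $\operatorname{wcol}_{8n}(G)\ge n^3/16$.*

The construction turns out to be the only obstruction missing from [6, 7]. To state this, call a connected graph with a nonempty set of *marked* vertices a *pattern*. For a pattern $Y$ and $d\ge1$, define rooted patterns $T_{h,d}(Y)$ as follows.

- $T_{0,d}(Y)$ is a single marked vertex, the root.
- For $h\ge1$, take a marked root and $d$ disjoint copies of $Y$. Join the root to every marked vertex of these copies. Identify each of those marked vertices with the root of its own copy of $T_{h-1,d}(Y)$. All marks are kept.

For a class $\mathcal Y$ of patterns, let $\mathsf T\mathcal Y=\{T_{h,d}(Y):Y\in\mathcal Y,\ h,d\ge1\}$. Let $\Gamma_g$ be the $g\times g$ grid with only its first row marked. Define
$$\mathcal A_0=\{K_1\},\qquad \mathcal L_0=\{\text{paths}\},\qquad \mathcal D_2=\{\Gamma_g:g\ge1\},$$
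where all vertices are marked in $\mathcal A_0$ and $\mathcal L_0$, and put
$$\mathcal A_{a+1}=\mathsf T\mathcal A_a,\qquad \mathcal L_{a+1}=\mathsf T\mathcal L_a,\qquad \mathcal D_{a+1}=\mathsf T\mathcal D_a .$$
Marks are ignored when these classes are compared with classes of graphs.

**Theorem 2.** *Let $\mathcal C$ be a proper minor-closed class containing $K_1$. Let $a$ be the largest integer such that $\mathcal A_a\subseteq\mathcal C$, or $a\ge2$ and $\mathcal D_a\subseteq\mathcal C$. Then*
$$\operatorname{wcol}_r(\mathcal C)=\begin{cases}\Theta(r^a\log r)&\text{if }\mathcal L_a\subseteq\mathcal C,\\ \Theta(r^a)&\text{otherwise.}\end{cases}$$

The integer $a$ exists because $K_{a+1}\in\mathcal A_a$ and $K_{a-1}\in\mathcal D_a$.

**Corollary 3.** *The maximum $r$-th weak coloring number is:*

1. *$\Theta(r^3)$ for graphs embeddable in any fixed surface;*
2. *$\Theta(r^{t-2})$ for $K_t$-minor-free graphs, $t\ge2$;*
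3. *$\Theta(r^s)$ for $K_{s,t}$-minor-free graphs, $t\ge s\ge3$;*
4. *$\Theta(r^k)$ for graphs with Colin de Verdière parameter at most $k$, where $k\ge3$;*
5. *$O(r^{t-1})$ for $X$-minor-free graphs, if $X$ has treedepth $t\ge1$.*

There are two main new ingredients. The first is a quadratic lower bound for a piece of the binary tiling of the hyperbolic plane (Section 2). The second is a reduction to bounded treewidth, at additive cost $O(r)$, when a marked grid is excluded (Section 4). The framework of Section 3 and the induction scheme of Section 5 are adapted from [6, 7].

Logarithms have base 2. We identify vertex sets with the subgraphs they induce. Connected sets are nonempty, and $N(C)$ denotes the set of neighbors of $C$ outside $C$. A *model* of a graph $Y$ consists of disjoint connected *branch sets*, one per vertex of $Y$, with an edge between the branch sets of any two adjacent vertices.

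## 2. Lower bounds

For a pattern $Y$, let $\omega_r(Y)$ be the minimum, over all orders of $V(Y)$, of the largest number of vertices weakly $r$-reached from a *marked* vertex. Thus $\omega_r(Y)\le\operatorname{wcol}_r(Y)$.

Let $\mathbb H_n$ be obtained from the complete binary tree with levels $0,\dots,n$ by joining consecutive vertices of each level, from left to right. Mark the $2^n$ vertices of level $n$, which we still call leaves. In the natural plane drawing, the leaves lie on the outer face. Every inner face has length 3 or 4, and every vertex lies on at most five inner faces.

**Lemma 4.** *If $m\ge1$ and $|Z|\le m/2$, then some component of $\mathbb H_m-Z$ contains at least $2^{m-1}$ leaves and has diameter at most $7m$.*

*Proof.* Let $z=|Z|$. One of the last $z+1$ levels misses $Z$. Let $C$ be the component containing that level. A vertex of $Z$ below this level has at most $2^{z-1}$ leaves in its subtree. Hence at most $z2^{z-1}\le2^{2z-1}\le2^{m-1}$ leaves lie outside $C$.

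We bound the diameter by a cycle-space argument in the style of Timár [14]. Take distinct $x,y\in C$. Let $P$ be the $x$–$y$ path in the binary tree, and let $Q$ be an $x$–$y$ path in $C$. Modulo 2, $E(P)+E(Q)$ is a sum of boundaries of distinct inner faces. Write this sum as $\Sigma_1+\Sigma_2$, where $\Sigma_1$ comes from the faces meeting $Z$. Put
$$E=E(P)+\Sigma_1=E(Q)+\Sigma_2 .$$
The odd-degree vertices of $E$ are exactly $x$ and $y$, so $E$ contains an $x$–$y$ path. By the second expression, no edge of $E$ is incident with $Z$. At most $5z$ inner faces meet $Z$, and each has at most two edges not incident with $Z$. The first expression therefore gives $|E|\le2m+10z\le7m$. ∎

**Lemma 5.** *$\omega_{7n}(\mathbb H_n)\ge n^2/16$.*

*Proof.* Fix an order. Let $\nu(v)$ be the number of leaves that weakly $7n$-reach $v$. For $1\le m\le n$, let $Z_m=\{v:\nu(v)\ge2^{m-1}\}$.

The subtrees rooted at level $n-m$ induce $2^{n-m}$ disjoint copies of $\mathbb H_m$. We claim that each contains more than $m/2$ vertices of $Z_m$. Otherwise Lemma 4 gives a connected set that avoids $Z_m$, has diameter at most $7n$, and contains at least $2^{m-1}$ leaves. Its least vertex is weakly $7n$-reached by all these leaves and so belongs to $Z_m$, a contradiction.

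Thus $|Z_m|\ge2^{n-m}m/2$. Summing a geometric series for each vertex gives
$$2\sum_v\nu(v)\ \ge\ \sum_{m=1}^n2^{m-1}|Z_m|\ \ge\ 2^n\sum_{m=1}^n\frac m4\ \ge\ 2^n\,\frac{n^2}8 .$$
So a leaf weakly $7n$-reaches at least $n^2/16$ vertices on average. ∎

The next lemma is the amplification argument of [3, 9], applied to patterns.

**Lemma 6.** *If $h\ge1$ and $d\ge h\,\omega_r(Y)$, then $\omega_{r+h}(T_{h,d}(Y))\ge h\,\omega_r(Y)$.*

*Proof.* Fix an order and let $x_0$ be the root. For $i<h$, suppose $x_i$ is the root of a copy of $T_{h-i,d}(Y)$, and consider the $d$ copies of $Y$ joined to it there. If each contains a marked vertex smaller than $x_i$, then $x_i$ weakly 1-reaches $d$ vertices and we are done.

Otherwise, choose a copy whose marked vertices are all larger than $x_i$. Let $x_{i+1}$ be a marked vertex that weakly $r$-reaches at least $\omega_r(Y)$ vertices within this copy.

We obtain a path $x_0x_1\dots x_h$ with $x_0<\dots<x_h$. So $x_h$ weakly $(r+h)$-reaches all the vertices counted in the $h$ disjoint copies. ∎

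*Proof of Theorem 1.* Adding a vertex adjacent to all leaves of $\mathbb H_n$ preserves planarity. The graph $T_{n,d}(\mathbb H_n)$ is built from such graphs by gluing at cut vertices, so it is planar. Apply Lemmas 5 and 6 with $d$ large. ∎

**Proposition 7.** *Let $\mathcal C$ be minor-closed. If $\mathcal C$ contains $\mathcal A_a$ or $\mathcal D_a$, then $\operatorname{wcol}_r(\mathcal C)=\Omega(r^a)$. If it contains $\mathcal L_a$, then $\operatorname{wcol}_r(\mathcal C)=\Omega(r^a\log r)$.*

*Proof.* Apply Lemma 6 repeatedly with $h=n$. Each application multiplies the lower bound by $n$ and adds $n$ to the radius. For $\mathcal A_a$, start from $K_1$. For $\mathcal L_a$, start from the path on $2n$ vertices, which has $\omega_n\ge\log n$ by [9, Theorem 1].

For $\mathcal D_a$, start from $\mathbb H_n$ and apply the lemma $a-2$ times. We check that the result is a minor of a member of $\mathcal D_a$. Represent level $i$ of $\mathbb H_n$ by dividing row $n-i+1$ of $\Gamma_{2^n}$ into $2^i$ equal intervals. This gives a model in which the branch set of each marked vertex contains a marked vertex. By induction on $h$, such a model of $Y$ in $Y'$ gives such a model of $T_{h,d}(Y)$ in $T_{h,d}(Y')$, with the root in the branch set of the root. ∎

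## 3. Framework for the upper bounds

From now on $G$ is connected and $r\ge2$.

### Families and models

A *family* in $G$ is a collection $\mathcal F$ of connected vertex sets that is closed under taking connected supersets. We write $\mathcal F|C$ for the members contained in $C$. A set *hits* $\mathcal F$ if it meets every member.

An *$\mathcal F$-model* of a pattern is a model in which the branch sets of all marked vertices belong to $\mathcal F$. When all vertices are marked, these are the rich models of [6]. Note that a connected set containing an $\mathcal F$-model belongs to $\mathcal F$.

### The cost of a family

Given an order of a set $S\subseteq V(G)$, a vertex $u\in V(G)$ *reaches* $v\in S$ if $v$ is the least vertex of $S$ on some $u$–$v$ path of length at most $r$. Following [6], let $\operatorname{wcol}_r(G,S)$ be the minimum, over orders of $S$, of the largest number of vertices reached from one vertex of $G$.

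Suppose that $S_C\subseteq C$ for each component $C$ of $G-S$. Placing $S$ first gives
$$\operatorname{wcol}_r\Big(G,\ S\cup\bigcup_CS_C\Big)\le\operatorname{wcol}_r(G,S)+\max_C\operatorname{wcol}_r(C,S_C).\tag{1}$$
An empty maximum is zero. A ball of radius $r$ contains at most $2r+1$ vertices of any shortest path. Hence a union $Q$ of $m$ shortest paths satisfies $\operatorname{wcol}_r(G,Q)\le3mr$.

Call $S$ *$m$-neat* if $G-C$ has at most $m$ components for every component $C$ of $G-S$. *Neat* means 1-neat. Every connected set is neat. Define
$$\kappa_r(G,\mathcal F)=\min\{\operatorname{wcol}_r(G,S): S\text{ is neat and hits }\mathcal F\}.$$
If $\mathcal F$ consists of all connected sets, then every model is an $\mathcal F$-model and $\kappa_r(G,\mathcal F)=\operatorname{wcol}_r(G)$.

**Lemma 8.**

(a) *Let $C$ be a connected set such that $G-C$ has at most $m$ components. There is $Q\subseteq C$ with $\operatorname{wcol}_r(C,Q)\le3mr$ such that $G-D$ has at most one component for every component $D$ of $C-Q$.*

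(b) *If an $m$-neat set $S$ hits $\mathcal F$, then $\kappa_r(G,\mathcal F)\le\operatorname{wcol}_r(G,S)+3mr$.*

(c) *For any families $\mathcal F$ and $\mathcal E$,*
$$\kappa_r(G,\mathcal F)\le\kappa_r(G,\mathcal E)+\max_{C\text{ connected},\ C\notin\mathcal E}\kappa_r(C,\mathcal F|C)+6r .$$

*Proof.* (a) If $C=V(G)$, take $Q=\emptyset$. Otherwise, for each component of $G-C$ choose an adjacent vertex of $C$. Join the first chosen vertex to all chosen vertices by shortest paths in $C$, and let $Q$ be their union. Then $(G-C)\cup Q$ is connected, and every component of $C-Q$ has a neighbor in it.

(b) Apply (a) to each component of $G-S$ and use (1).

(c) Take an optimal set $S$ for $\mathcal E$. No component $C$ of $G-S$ belongs to $\mathcal E$. In each one take an optimal set $S_C$ for $\mathcal F|C$. The union of these sets with $S$ hits $\mathcal F$. It is 2-neat, since $G-D=(G-C)\cup(C-D)$ for a component $D$ of $C-S_C$. Apply (1) and (b). ∎

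### Cited tools

**Tool A** ([6, Lemma 7], derived from [1]). *For all $k,d$ there is $\delta$ with the following property. If $G$ is $K_k$-minor-free and $\mathcal F$ has no $d$ pairwise disjoint members, then $\mathcal F$ is hit by a connected set $S$ with $\operatorname{wcol}_r(G,S)\le\delta r$. In particular, $\kappa_r(G,\mathcal F)\le\delta r$.*

**Tool B** ([6, Section 7.2, Lemma 43]). *For every $\tau$ and every tree $Y$ with all vertices marked, there is $c$ with the following property. If $\operatorname{tw}(G)\le\tau$ and $G$ has no $\mathcal F$-model of $Y$, then $\mathcal F$ is hit by a set $S$ with $\operatorname{wcol}_r(G,S)\le c\log r$ such that $|N(C)|\le c$ for every component $C$ of $G-S$.*

**Tool C** ([6, Section 7.1, Lemmas 36 and 37], using [2]). *If $\operatorname{tw}(G)\le\tau$, then every set of $m$ vertices is contained in a 2-neat set of size at most $2m(\tau+1)$.*

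A *separation* is a pair $(A,B)$ of sets with union $V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. Given $W\subseteq V(G)$, call $(A,B)$ *light* if $|A\cap W|<|W|/3$.

Call $W$ *$p$-solid* if, for every separation $(A,B)$ of order at most $p$, one of $(A,B)$ and $(B,A)$ is light. The light separations of order at most $p$ then form a tangle of order $p+1$, since three light sides cannot cover $W$. We state the last tool for these tangles.

**Tool D.** *Let $W$ be $p$-solid. Let $\rho(X)$ be the least order of a light separation $(A,B)$ of order at most $p$ with $X\subseteq A$, or $p+1$ if there is none.*

(a) [13, Section 12] *$\rho$ is the rank function of a matroid on $V(G)$.*

(b) [11, Theorem 1.2] *For every $g$ there is $\theta(g)$, depending only on $g$, with the following property. If $p\ge\theta(g)$ and $Z$ is an independent set of this matroid of size $g$, then $G$ has a model of $\Gamma_g$ in which the branch set of every marked vertex meets $Z$.*

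## 4. Excluding a marked grid

For a family $\mathcal F$, define two subfamilies.

- $\mathcal F^\circ$ consists of the connected sets containing two disjoint members of $\mathcal F$.
- $\mathcal F^\dagger$ consists of the connected sets $H$ such that, for all $x,y\in H$ (possibly equal), some $x$–$y$ path in $H$ is disjoint from some member of $\mathcal F|H$.

To see that $\mathcal F^\dagger$ is closed under connected supersets, reroute a path in the superset between its first and last vertices in $H$.

Put $\mathcal F_0=\mathcal F$ and $\mathcal F_{i+1}=(\mathcal F_i^\circ)^\dagger$. These families decrease, and every $H\in\mathcal F_{i+1}$ has the following properties.

- **(P1)** $H$ contains two disjoint members of $\mathcal F_i$.
- **(P2)** For all $x,y\in H$, the set $H$ contains an $x$–$y$ path and a member of $\mathcal F_i$ disjoint from that path.

Replacing $\mathcal F$ by $\mathcal F_h$ costs little.

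**Lemma 9.** *If $G$ is $K_k$-minor-free, then $\kappa_r(G,\mathcal F)\le\kappa_r(G,\mathcal F_h)+O_{k,h}(r)$.*

*Proof.* Let $\mathcal E$ be a family and $C$ a connected set. If $C\notin\mathcal E^\circ$, then $\kappa_r(C,\mathcal E|C)=O_k(r)$ by Tool A. If $C\notin\mathcal E^\dagger$, there are $x,y\in C$ such that every $x$–$y$ path in $C$ hits $\mathcal E|C$. A shortest such path gives $\kappa_r(C,\mathcal E|C)\le3r$. Now apply Lemma 8(c) $2h$ times. ∎

In return, members of $\mathcal F_h$ can be shrunk so that deleting them preserves connectivity.

**Lemma 10.** *Let $U\subseteq V(G)$ with $|U|\le n$, and let $\ell=n+n4^n$. Let $H_1,\dots,H_m$ be disjoint members of $\mathcal F_\ell$. Then there are sets $M_i\in\mathcal F$ with $M_i\subseteq H_i\setminus U$ such that, for all $A,B\subseteq U$, the maximum number of disjoint $A$–$B$ paths is the same in $G-\bigcup_iM_i$ as in $G$.*

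*Proof.* We shrink the sets $H_i$ in rounds, so that after $t$ rounds they all belong to $\mathcal F_{\ell-t}$. By (P2) with $x=y$, at most $n$ rounds make them disjoint from $U$.

Now suppose that, for some $A,B\subseteq U$, the graph $G-\bigcup_iH_i$ has $j$ disjoint $A$–$B$ paths and $G$ has $j+1$. Contract each $H_i$ to a vertex. We claim that the resulting graph has $j+1$ disjoint $A$–$B$ paths. Otherwise Menger's theorem gives a separator of size at most $j$. It consists of one vertex from each of the $j$ paths avoiding $\bigcup_iH_i$. Thus it contains no contracted vertex and also separates $A$ from $B$ in $G$, a contradiction.

Each contracted vertex lies on at most one of these $j+1$ paths. By (P2), we can lift the paths to $G$ and, in one round, shrink each $H_i$ to avoid them. Shrinking preserves all path systems found earlier. At most $n$ rounds are therefore needed for each of the at most $4^n$ pairs $(A,B)$. Let $M_i$ be the final sets. ∎

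**Lemma 11.** *For every $g$ there are $p,h$ with the following property. Suppose that $G$ has no $\mathcal F$-model of $\Gamma_g$, and let $W\subseteq V(G)$ with $|W|\le3(p+1)$. Then there is a set $Z$ with $|Z|\le p$ such that each component of $G-Z$ belonging to $\mathcal F_h$ contains at most $2|W|/3$ vertices of $W$.*

*Proof.* Put
$$m=2g,\quad p=\max\{\theta(g),m^2\},\quad n=3(p+1)+m,\quad \ell=n+n4^n,\quad h=\ell+m .$$
Suppose the conclusion fails. Then, whenever $|Z|\le p$, some component $\beta(Z)\in\mathcal F_h$ of $G-Z$ contains more than $2|W|/3$ vertices of $W$. Hence $W$ is $p$-solid, and $\beta(A\cap B)$ is disjoint from $A$ for every light separation $(A,B)$ of order at most $p$. We use the matroid of Tool D.

*Step 1. There are disjoint $H_1,\dots,H_m\in\mathcal F_\ell$ and vertices $u_i\in H_i$ such that $\{u_1,\dots,u_m\}$ is independent.*

Suppose first that, for some $H\in\mathcal F_h$, all members of $\mathcal F_\ell|H$ have rank at least $m$. By (P1), there are $m$ disjoint such members, and we can choose the $u_i$ greedily.

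Otherwise every member of $\mathcal F_h$ contains a member of $\mathcal F_\ell$ of rank less than $m$. We choose such members one at a time. Suppose $H_1,\dots,H_i$ have been chosen, where $0\le i<m$. The matroid closure $X$ of their union has rank less than $m^2\le p$. So $X\subseteq A$ for some light separation $(A,B)$ of order at most $p$. Choose $H_{i+1}\in\mathcal F_\ell$ of rank less than $m$ inside $\beta(A\cap B)$. It is disjoint from $X$, so any $u_{i+1}\in H_{i+1}$ extends the independent set.

*Step 2. Contracting members of $\mathcal F$.*

Apply Lemma 10 with $U=W\cup\{u_1,\dots,u_m\}$. Let $G'$ be obtained by contracting each $M_i$ to a vertex $x_i$. Note that $U\subseteq V(G')$.

Let $(A',B')$ be a separation of $G'$ of order $s\le p$. The subgraph $G-\bigcup_iM_i$ of $G'$ has at most $s$ disjoint paths between $U\cap A'$ and $U\cap B'$, so the same holds in $G$. By Menger's theorem, $G$ has a separation $(A,B)$ with
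$$|A\cap B|\le s,\qquad U\cap A'\subseteq A,\qquad U\cap B'\subseteq B.\tag{2}$$
If $(A,B)$ is light, so is $(A',B')$. If $(B,A)$ is light, so is $(B',A')$. Thus $W$ is $p$-solid in $G'$. Since a separation cannot be light in both directions, $(A,B)$ is light exactly when $(A',B')$ is.

*Step 3. The set $\{x_1,\dots,x_m\}$ has rank at least $g$ in $G'$.*

Otherwise it lies in $A'$ for a light separation $(A',B')$ of order $s<g$. The images of the $H_i$ in $G'$ are disjoint connected sets, and the $i$-th contains both $x_i$ and $u_i$. At least $m-s$ of them miss $A'\cap B'$ and hence lie in $A'$. So the light separation $(A,B)$ from (2) has order at most $s$, while $A$ contains at least $m-s>s$ of the $u_i$. This contradicts their independence.

By Tool D(b), $G'$ has a model of $\Gamma_g$ in which each marked branch set contains some $x_i$. Undoing the contractions gives an $\mathcal F$-model of $\Gamma_g$ in $G$, a contradiction. ∎

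**Theorem 12.** *For every $g$ there are $h,\tau$ with the following property. If $G$ has no $\mathcal F$-model of $\Gamma_g$, then some set $R$ hitting $\mathcal F_h$ satisfies:*

- *$|N(D)|\le\tau$ for every component $D$ of $G-R$;*
- *contracting each such $D$ to a vertex $v_D$ gives a graph of treewidth at most $\tau$.*

*Proof.* Take $p,h$ from Lemma 11 and put $\tau=4(p+1)$. If $V(G)\notin\mathcal F_h$, take $R=\emptyset$. Otherwise we use the standard recursive construction of a tree decomposition from balanced separators. Starting with $V(G)$, we process sets $C\in\mathcal F_h$ with $|N(C)|\le3(p+1)$.

Apply Lemma 11 in $G$ with $W=N(C)$ to obtain $Z$. Choose $v\in C$ and let $Z_C=(Z\cap C)\cup\{v\}$. Add $Z_C$ to $R$ and create the bag $N(C)\cup Z_C$, which has size at most $\tau$. Let $D$ be a component of $C-Z_C$. Then $N(D)$ lies in this bag.

If $D\in\mathcal F_h$, then the component $D^*$ of $G-Z$ containing $D$ also belongs to $\mathcal F_h$. We have $N(D)\subseteq(W\cap D^*)\cup Z\cup\{v\}$, and so $|N(D)|\le3(p+1)$. Process $D$ as a child of $C$.

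If $D\notin\mathcal F_h$, it is a component of the final graph $G-R$. Attach the leaf bag $N(D)\cup\{v_D\}$.

These bags form a tree decomposition of the contracted graph of width at most $\tau$. No component of $G-R$ belongs to $\mathcal F_h$, so $R$ hits $\mathcal F_h$. ∎

## 5. The induction

### Peeling

**Lemma 13.** *Let $1\le j\le m$ and $b\ge1$. Suppose that for every $C\in\mathcal F$ such that $G-C$ has between one and $j$ components, there is $S_C\subseteq C$ with $\operatorname{wcol}_r(C,S_C)\le b$ such that every component $D$ of $C-S_C$ satisfies:*

- *$G-D$ has at most $m$ components;*
- *if $D\in\mathcal F$, then $G-D$ has at most $j$ components and $N_G(D)\subseteq S_C$.*

*Then $\mathcal F$ is hit by an $m$-neat set $S$ with $\operatorname{wcol}_r(G,S)\le(r+1)b$.*

*Proof.* For $C=V(G)$, a single vertex $S_C$ has the stated properties. Starting from $V(G)$, process a set $C$ by removing $S_C$ and then processing each component of $C-S_C$ that belongs to $\mathcal F$. For $C\neq V(G)$, the second property forces $S_C\ne\emptyset$, so the process terminates. The union $S$ of the removed sets is $m$-neat and hits $\mathcal F$.

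Order the sets $S_C$ by increasing recursion depth, with an optimal order inside each. If $u$ reaches $v\in S_C$, the witnessing path avoids $N(C)$, whose vertices come earlier. So the path lies in $C$. Hence $u$ reaches at most $b$ vertices of $S_C$, and none unless $u\in C$.

The processed sets containing $u$ form a chain $C_0\supset\dots\supset C_n$ with $N(C_{i+1})\subseteq C_i$. If $n\ge r$, every vertex within distance $r$ of $u$ lies in $C_{n-r}$, which misses $S_{C_i}$ for $i<n-r$. Thus at most $r+1$ sets contribute. ∎

For disjoint connected sets $A$ and $C$, let $\mathcal F^A|C$ be the family of members of $\mathcal F|C$ that have a neighbor in $A$.

**Observation 14.** *If $C$ contains $d+1$ disjoint $(\mathcal F^A|C)$-models of $Y$, then $G$ has an $\mathcal F$-model of $T_{1,d}(Y)$.*

Indeed, use the first $d$ models for the copies of $Y$. For the root, use $A$ together with one marked branch set of the last model.

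### Bounded treewidth

**Lemma 15.** *Let $Y$ be a tree with all vertices marked. Put $\lambda(r)=1$ if $Y$ is a path, and $\lambda(r)=\log r$ otherwise. For all $\tau,d$ there is $c$ such that the following hold whenever $\operatorname{tw}(G)\le\tau$.*

(a) *If $G$ has no $\mathcal F$-model of $Y$, then $\mathcal F$ is hit by a set $S$ with $\operatorname{wcol}_r(G,S)\le c\lambda(r)$ such that $|N(C)|\le c$ for every component $C$ of $G-S$.*

(b) *If $G$ has no $\mathcal F$-model of $T_{1,d}(Y)$, then $\mathcal F$ is hit by a $c$-neat set $S$ with $\operatorname{wcol}_r(G,S)\le cr\lambda(r)$.*

*Proof.* (a) By Tool B, we may assume that $Y$ is the $n$-vertex path $P_n$. We show by induction that $c=(n-1)(\tau+1)$ works. For $n=1$ the family is empty.

Let $n\ge2$. Two disjoint $\mathcal F$-models of $P_{n-1}$ could be joined by a shortest path. Keeping the longer half of each would give an $\mathcal F$-model of a path with at least $2\lceil n/2\rceil\ge n$ vertices. So the connected sets containing an $\mathcal F$-model of $P_{n-1}$ pairwise intersect. By the Helly property of subtrees, one bag of an optimal tree decomposition meets them all. Remove this bag, apply induction in each component, and use (1).

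(b) Choose a tree $Y'$ containing $d+1$ disjoint copies of $Y$, and take it to be a path if $Y$ is a path. Let $c'$ be the constant from (a) for $Y'$. We verify the hypothesis of Lemma 13 with $j=2$ and $m=2c'+2$.

Let $A_1,A_2$ be the components of $G-C$, possibly equal. By Observation 14, $C$ has no $(\mathcal F^{A_i}|C)$-model of $Y'$. Apply (a) in $C$ for $A_1$, and then in each remaining component for $A_2$. We obtain a set $S^0\subseteq C$ hitting both families, with $\operatorname{wcol}_r(C,S^0)\le2c'\lambda(r)$. Each component $D$ of $C-S^0$ has at most $2c'$ neighbors in $C$, so $G-D$ has at most $2c'+2$ components.

If $D\in\mathcal F$, then $D$ has no neighbor in $A_1\cup A_2$, so $|N_G(D)|\le2c'$. By Tool C, there is a 2-neat set $X_D\supseteq N_G(D)$ in $G$ of size at most $4c'(\tau+1)$. Let $S_C$ consist of $S^0$ and all these sets $X_D\cap D$.

The components of $D-X_D$ are components of $G-X_D$, and they have no neighbors outside $C$. So $S_C$ has both required properties. By (1), $\operatorname{wcol}_r(C,S_C)=O(\lambda(r))$. ∎

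### The base case

Let $\varphi$ be a function with $\varphi(r)\ge r$. For classes of patterns, write
$$[\mathcal Y_1,\dots,\mathcal Y_n]\preceq\varphi$$
if the following holds. For every $k$ and every choice of $Y_i\in\mathcal Y_i$, there is $c$ such that $\kappa_r(G,\mathcal F)\le c\varphi(r)$ whenever $G$ is connected, is $K_k$-minor-free, and has no $\mathcal F$-model of any $Y_i$.

Put $\mathsf T_1\mathcal Y=\{T_{1,d}(Y):Y\in\mathcal Y,\ d\ge1\}$.

**Proposition 16.** *$[\mathsf T_1\mathcal L_0]\preceq r$ and $[\mathsf T_1\mathcal A_1,\mathcal D_2]\preceq r\log r$.*

*Proof.* An $\mathcal F$-model of $\Gamma_{dn+1}$ gives one of $T_{1,d}(P_n)$: merge one marked branch set and all unmarked ones to form the root. So in both cases, $G$ has no $\mathcal F$-model of some fixed $\Gamma_g$, and none of some fixed $T_{1,d}(Y)$, where $Y$ is a tree with all vertices marked. Let $\lambda$ be as in Lemma 15.

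Take $h,\tau,R$ from Theorem 12. By Lemma 9, it suffices to prove $\kappa_r(G,\mathcal F_h)=O(r\lambda(r))$.

Let $G'$ be the contracted graph and $\pi:V(G)\to V(G')$ the contraction map. Let $\mathcal F'$ consist of the connected sets of $G'$ whose preimages belong to $\mathcal F$. Then $G'$ has no $\mathcal F'$-model of $T_{1,d}(Y)$. By Lemma 15(b), $\mathcal F'$ is hit by a $c$-neat set $S'$ with $\operatorname{wcol}_{r+1}(G',S')=O(r\lambda(r))$.

Put $\psi(s)=\{s\}$ for $s\in R$, and $\psi(v_D)=N(D)$ for contracted vertices. Let $S=\bigcup_{s\in S'}\psi(s)$, a subset of $R$. We use the following immediate fact:

$(*)$ If a connected set of $G$ meets $R$ and its image contains $s$, then it meets $\psi(s)$.

*$S$ hits $\mathcal F_h$.* A member of $\mathcal F_h$ meets $R$. Its image belongs to $\mathcal F'$ and so meets $S'$. Apply $(*)$.

*Few vertices of $S$ are reached.* Fix an optimal order of $S'$. For $v\in S$, let $s(v)$ be the least $s\in S'$ with $v\in\psi(s)$. Order $S$ by $s(v)$, breaking ties arbitrarily.

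Suppose $u$ reaches $v$ along a path $P$. By $(*)$, $\pi(P)$ contains no vertex of $S'$ smaller than $s(v)$. Also, $s(v)$ is equal or adjacent to $v$ in $G'$. So $\pi(u)$ reaches $s(v)$ within $r+1$ steps. Therefore
$$\operatorname{wcol}_r(G,S)\le\tau\operatorname{wcol}_{r+1}(G',S')=O(r\lambda(r)).$$

*$S$ is $\max\{c,\tau\}$-neat.* Let $D$ be a component of $G-S$. If $D$ meets $\pi^{-1}(S')$, then $D$ is a component of $G-R$. In this case $G-D$ has at most $|N(D)|\le\tau$ components.

Otherwise $D\subseteq\widehat C=\pi^{-1}(C)$ for a component $C$ of $G'-S'$. The graph $G-\widehat C$ has at most $c$ components. Each component of $G-D$ contains a vertex of $S$. Each vertex of $S$ lies in, or has a neighbor in, the set $\pi^{-1}(S')\subseteq G-\widehat C$. So each component of $G-D$ contains a component of $G-\widehat C$.

Lemma 8(b) completes the proof. ∎

### The two inductive steps

**Proposition 17.** *If $[\mathcal Y_1,\dots,\mathcal Y_n]\preceq\varphi$, then $[\mathsf T_1\mathcal Y_1,\dots,\mathsf T_1\mathcal Y_n]\preceq r\varphi$.*

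*Proof.* Suppose $G$ is $K_k$-minor-free and has no $\mathcal F$-model of any $T_{1,d_i}(Y_i)$. We verify the hypothesis of Lemma 13 with $j=m=1$.

Let $C\in\mathcal F$ be such that $A=G-C$ is connected. Let $\mathcal E$ be the family of connected subsets of $C$ containing an $(\mathcal F^A|C)$-model of some $Y_i$. By Observation 14, $\mathcal E$ has at most $\sum_id_i$ disjoint members. Tool A, Lemma 8(c) and the hypothesis give $\kappa_r(C,\mathcal F^A|C)=O(\varphi(r))$.

Let $S^0$ attain this value. For every component $D$ of $C-S^0$, the graph $G-D=A\cup(C-D)$ has at most two components. Apply Lemma 8(a) to each $D$, and add the resulting sets to $S^0$ to form $S_C$.

Then $\operatorname{wcol}_r(C,S_C)=O(\varphi(r))$, and every component of $C-S_C$ has a connected complement in $G$. A component belonging to $\mathcal F$ has no neighbor in $A$, because $S_C$ hits $\mathcal F^A|C$. So Lemma 13 applies. ∎

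**Proposition 18.** *Let $n\ge0$. If $[\mathsf T_1\mathcal Y,\mathcal Z_1,\dots,\mathcal Z_n]\preceq\varphi$, then $[\mathsf T\mathcal Y,\mathcal Z_1,\dots,\mathcal Z_n]\preceq\varphi$.*

*Proof.* Fix $k$, $Y\in\mathcal Y$ and $Z_i\in\mathcal Z_i$. Suppose $G$ is $K_k$-minor-free and has no $\mathcal F$-model of $T_{h,d}(Y)$ or of any $Z_i$. We prove $\kappa_r(G,\mathcal F)=O(\varphi(r))$ by induction on $h$, for all $d$. The case $h=1$ is the hypothesis.

Let $h\ge2$ and $d'=d+|V(Y)|$. Let $\mathcal E\subseteq\mathcal F$ be the family of connected sets containing an $\mathcal F$-model of $T_{h-1,d'}(Y)$. There is no $\mathcal E$-model of any $Z_i$. We claim that there is also none of $T_{1,d}(Y)$.

Suppose $(B_y)$ is such a model. Fix one edge of $G$ representing each edge of $T_{1,d}(Y)$, and call the ends of these edges *terminals*. Let $y$ be a marked vertex other than the root. Then $B_y$ contains at most $|V(Y)|$ terminals. It also contains an $\mathcal F$-model of $T_{h-1,d'}(Y)$, which we enlarge to cover $B_y$.

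Deleting the root of $T_{h-1,d'}(Y)$ leaves $d'$ components, each adjacent to the root. Whenever the branch sets of such a component contain a terminal, merge them all into the branch set of the root. At least $d$ components remain. So $B_y$ contains an $\mathcal F$-model of $T_{h-1,d}(Y)$ whose root branch set contains all terminals of $B_y$. Replacing every such $B_y$ by this model gives an $\mathcal F$-model of $T_{h,d}(Y)$. This contradiction proves the claim.

The hypothesis now gives $\kappa_r(G,\mathcal E)=O(\varphi(r))$. By induction, $\kappa_r(C,\mathcal F|C)=O(\varphi(r))$ for every connected $C\notin\mathcal E$. Apply Lemma 8(c). ∎

## 6. Proofs of the main results

Propositions 16 and 18 give $[\mathcal L_1]\preceq r$ and $[\mathcal A_2,\mathcal D_2]\preceq r\log r$. Now apply Proposition 17, followed by Proposition 18 in each coordinate, and repeat. For every $a\ge1$ we obtain
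$$[\mathcal L_a]\preceq r^a,\qquad[\mathcal A_{a+1},\mathcal D_{a+1}]\preceq r^a\log r .$$

Let $\mathcal C$ be a proper minor-closed class, so that it excludes some $K_k$. Apply these bounds to each component of a graph in $\mathcal C$, with $\mathcal F$ the family of all connected sets. This gives:

- **(U1)** If $\mathcal L_a\not\subseteq\mathcal C$, then $\operatorname{wcol}_r(\mathcal C)=O(r^a)$.
- **(U2)** If $\mathcal A_{a+1}\not\subseteq\mathcal C$ and $\mathcal D_{a+1}\not\subseteq\mathcal C$, then $\operatorname{wcol}_r(\mathcal C)=O(r^a\log r)$.

Both statements also hold for $a=0$, with the condition on $\mathcal D_1$ omitted. In that case $\mathcal C$ excludes a path or a tree, respectively. It therefore has bounded treewidth [12], and Lemma 15(a) applies.

*Proof of Theorem 2.* The lower bounds are Proposition 7. By the maximality of $a$, (U2) applies. If $\mathcal L_a\not\subseteq\mathcal C$, then (U1) applies as well. ∎

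*Proof of Corollary 3.* Every block of $T_{h,d}(Y)$ becomes a subgraph of $Y$ after deleting one vertex. So if a 2-connected graph $X$ is a minor of $T_{h,d}(Y)$, then $X-v$ is a minor of $Y$ for some $v$. Also, all members of $\mathcal D_3$ are planar, as in the proof of Theorem 1.

1. Combine Theorem 1 with the upper bound in [4]. Alternatively, use part 3, since graphs on a fixed surface exclude some $K_{3,t}$.

2. By induction, all members of $\mathcal A_{t-2}$ are $K_t$-minor-free. On the other hand, $K_t\in\mathcal L_{t-2}$. Apply Proposition 7 and (U1).

3. By induction from $s=3$, all members of $\mathcal D_s$ are $K_{s,s}$-minor-free. Applying $T_{1,1}$ to $P_t$ exactly $s$ times gives a member of $\mathcal L_s$ containing $K_{s,t}$. Apply Proposition 7 and (U1).

4. We use the following properties of the Colin de Verdière parameter $\mu$ from [8]. It is minor-monotone, it is at most 3 on planar graphs, and $\mu(K_{k+2})=k+1$. Adding a vertex increases it by at most one, and gluing at a cut vertex preserves $\mu\le k$ for $k\ge3$. So the class contains $\mathcal D_k$ and excludes $K_{k+2}$. Apply Proposition 7 and part 2.

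5. By (U1), it suffices to show that every graph $X$ of treedepth at most $t$ is a subgraph of a member of $\mathcal L_{t-1}$. This is clear for $t=1$. For $t\ge2$, delete one vertex from each component of $X$ to obtain a graph of treedepth at most $t-1$. By induction, this is a subgraph of some $Y\in\mathcal L_{t-2}$. Each component of $X$ is then a subgraph of $T_{1,1}(Y)$, and $T_{2,d}(Y)$ contains $d$ disjoint copies of that graph. ∎
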